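\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=24mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\poly}{\operatorname{poly}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\title{On the quantum simulation of waves in polyhedral media\\ with polylogarithmic dependence on the frequency}
\author{Claude}
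\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Query-optimal quantum algorithms for linear dynamics, including Schr\"odingerization, have a cost proportional to the norm of the generator. For a wave equation this norm grows with the frequency, and the running time is exponential in the number of qubits that store the field. We remove this dependence for the acoustic wave equation in piecewise constant polyhedral media of any fixed dimension, with Dirichlet, Neumann or absorbing walls. For arbitrary data on a grid of width $h$, the exact solution at time $T$ is block-encoded to error $\varepsilon$ by a circuit of size polynomial in $T$, the size of the geometry, $\log(1/h)$ and $\log(1/\varepsilon)$. No oracle and no high-frequency asymptotics are used. The algorithm is a recursive domain decomposition, graded toward every face of the geometry, whose condition number is controlled by a smoothing estimate on cones. We also prove that deciding where the energy of one explicit wave packet ends up is BQP-complete, already for a planar polygon made of two materials.
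\end{abstract}

\tableofcontents

\section{Introduction}

A few hundred qubits can hold a field sampled at more points than fit in any classical memory. This makes partial differential equations (PDEs) a natural target for quantum computing. Wave propagation is a standard test case, since a field of wavenumber $k$ in $d$ dimensions has about $k^d$ degrees of freedom. The main question is whether the running time can be compressed as strongly as the memory.

Existing time-domain algorithms fall into three groups. The first applies Hamiltonian simulation to a discretized lossless equation \cite{CJO}. The second treats absorbing media and walls, where the dynamics is non-unitary, by Schr\"odingerization \cite{JLY,JZ,NT} or by linear combination of Hamiltonian simulation (LCHS) \cite{ALL}. Jin, Liu, Ma, Peng and Yu \cite{JLMPY} and Low and Somma \cite{LS} reduced the cost of these methods to $\widetilde{\mathcal O}(\alpha_AT\log(1/\varepsilon))$ queries, where $\alpha_A$ bounds the norm of the generator. See \cite{LiFeedback} for further refinements. The third group diagonalizes the equation by the quantum Fourier transform. Its cost is polylogarithmic in the resolution, but it needs a homogeneous medium and a geometry such as a box.

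In the first two groups $\alpha_A$ is of order $1/h$, hence at least of order $k$. Frequency-domain solvers likewise either assume a Fourier-diagonal operator \cite{Sol} or pay a condition number polynomial in $k$ \cite{GJM}. The resulting speedup over grid methods is polynomial in fixed dimension, as Montanaro and Pallister \cite{MP} found when they examined the approach of \cite{CJS} to scattering. The factor $\alpha_AT$ is unavoidable for a black-box generator. Geometric locality is not enough to remove it, because general local lattice dynamics can encode exponentially long quantum computations \cite{SF}. Which wave problems beyond the Fourier-diagonal ones can be fast-forwarded is raised as an open direction in \cite[Section~3.7]{LiPath}; see also \cite{PL}.

In this article we show that all piecewise constant acoustic media with Lipschitz polyhedral geometry can be fast-forwarded (Theorem~\ref{thm:main}). Reflection, refraction, grazing incidence, absorption, and diffraction by edges and corners are all included. The error is measured against the solution of the PDE itself. A corresponding result holds for the Helmholtz equation (Corollary~\ref{cor:helm}).

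We then show that the problem captures the full power of quantum computation (Theorem~\ref{thm:bqp}). The known BQP-completeness of coupled oscillators \cite{Bab} uses long-range couplings specified by circuits. Here the input is the vertex list of a planar polygon and a formula for one wave packet, and the output is the energy in a region. State preparation and readout are part of the algorithm.

The construction rests on the following observation. Near a point of a face, the medium is invariant under translations along that face, so a Fourier transform leaves a problem on a cone of lower dimension. Away from its apex, that cone is covered by simpler pieces, with a bounded number of pieces in each dyadic shell for a given geometry. Only logarithmically many shells lie between the wavelength and the size of the domain. Small shells would force small time steps on a marching scheme, but a wave spends correspondingly little time in them. We prove this in the form of a weighted resolvent estimate (Theorem~\ref{thm:smooth}). It implies that the linear system coupling the pieces has polylogarithmic condition number, which is the input required by the abstract framework of Theorem~\ref{thm:glue}.

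Several ingredients have a history. Induction over tangent cones is standard for corner problems \cite{Dauge}, and absorbing subproblems are used in classical domain decomposition \cite{GSV}. The smoothing estimate is a finite-difference version of the dilation commutator method \cite{Lavine,PV}, adapted to discontinuous coefficients. We use the quantum singular value transformation (QSVT) \cite{GSLW}, factored elliptic preconditioning in the spirit of \cite{DP}, and amplified products of contractions as in \cite{FLT}. Simulation of continuous variables on qubits is studied in \cite{LBL}. Interferometric simulation of quantum logic goes back to \cite{CAK}, where exponentially many optical elements are used, and computation with many qubits stored in one oscillator is developed in \cite{BDK}.

Table~\ref{tab} compares our result with earlier methods.

\begin{table}[htb]
\centering
\caption{Cost of block-encoding the wave propagator at mesh width $h$, for fixed dimension and geometry. In the dissipative case, preparing the normalized solution adds a factor $\|\bm U_0\|/\|\bm U(T)\|$.}\label{tab}
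\small
\begin{tabular}{c|c|c}
\hline\hline
Method & Medium & Cost\\ \hline
Hamiltonian simulation \cite{CJO} & lossless, with obstacles & $\widetilde{\mathcal O}(T/h)$\\
Schr\"odingerization \cite{JLMPY}, LCHS \cite{LS} & dissipative & $\widetilde{\mathcal O}((T/h)\log\frac1\varepsilon)$ queries\\
Fourier diagonalization (see \cite{LiPath}) & homogeneous box & $\poly\log(T/(h\varepsilon))$ gates\\
This work & polyhedral, dissipative & $\poly(T,\log\frac1h,\log\frac1\varepsilon)$ gates\\
\hline\hline
\end{tabular}
\end{table}

\paragraph{Notation.}
The dimension $d$ is fixed. Unmarked norms are $L^2$ norms or the induced operator norms. We write $D=-\ii\nabla$, $\one_Q$ for the indicator of $Q$, and $X^+$ for the pseudo-inverse of $X$. Functions on a subset of $\R^m$ are extended by zero.

The number $N$ bounds $M,T,n$ and $\log(1/\varepsilon)$ below, as well as the bit lengths and the absolute logarithms of all scale parameters in use. A quantity is \emph{moderate} if it is at most $2^{\poly(N)}$. \emph{We write $f\lesssim g$ for $f\le\poly(N)\,g$.} All polynomials depend only on $d$. Introducing a new moderate parameter replaces $N$ by $\poly(N)$, and this is nested only $\mathcal O(d)$ times.

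\paragraph{Organization of the paper.}
Section~\ref{sec:method} states the main theorem and develops the abstract complexity analysis. Section~\ref{sec:polylog} applies it to cones, to the resolvent and to the evolution. Section~\ref{sec:bqp} proves BQP-completeness. Section~\ref{sec:est} contains the smoothing and discretization estimates, and the last section discusses the scope of the results.

\section{The domain decomposition method for non-unitary wave dynamics}\label{sec:method}

\subsection{Waves in polyhedral media}

Consider the acoustic system
\begin{equation}\label{eq:wave}
\begin{cases}
\rho\,\partial_tp=\nabla\cdot(a\bm v)-\gamma p,\qquad \partial_t\bm v=\nabla p&\text{in }\Omega,\\
p=0\ \text{ on }\Gamma_D,\qquad a\bm v\cdot\bm n+\zeta p=0&\text{on }\Gamma=\partial\Omega\setminus\Gamma_D,
\end{cases}
\end{equation}
where $\bm n$ is the outer normal. It is the first-order form of $\rho u_{tt}+\gamma u_t=\nabla\cdot(a\nabla u)$. A \emph{polyhedral medium of size $M\ge2$} is specified as follows.
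\begin{itemize}
\item[\textbf{(M1)}] A box in $[-M,M]^d$ is conformingly triangulated by simplices that each contain a ball of radius $1/M$. The set $\Omega$ is the interior of a union of simplices, called cells, and $\overline\Omega$ lies in the open box.
\item[\textbf{(M2)}] For each $x\in\partial\Omega$ there is a unit vector $\bm e$ with $-\bm e\cdot\bm n\ge1/M$ on all boundary facets through $x$. The set $\Gamma_D$ is a union of connected components of $\partial\Omega$.
\item[\textbf{(M3)}] The coefficients $\rho,a\in[1/M,M]$ and $\gamma\in[0,M]$ are constant on each cell, and $\zeta\in[0,M]$ is constant on each facet of $\Gamma$.
\end{itemize}
Condition (M2) is a quantitative Lipschitz condition. The triangulation only describes the geometry and is unrelated to the wavelength.

In the variable $\bm U=(\sqrt\rho\,p,\sqrt a\,\bm v)$, the system generates a contraction semigroup $\e^{tA}$ on $L^2(\Omega)^{1+d}$, and $\|\bm U\|^2$ is the energy. The semigroup and its resolvent act as zero on functions supported outside $\Omega$.

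Let $\cH_n$ be the space of functions supported in $[-2^n,2^n)^d$ and constant on dyadic cubes of side $h=2^{-n}$. It is the state space of $d(2n+1)$ qubits. We use the same symbol in other dimensions and for vector-valued functions.

\begin{theorem}\label{thm:main}
Let a polyhedral medium of size $M$ and a time $T>0$ be given by rational numbers of at most $n$ bits each, and let $0<\varepsilon<1/2$. In time $\poly(M,T,n,\log(1/\varepsilon))$ one can construct a quantum circuit that block-encodes, with normalization $2$, a map $\mathcal S:\cH_n\to\cH_{n'}$ satisfying
\[
\|\mathcal S\bm U_0-\e^{TA}\bm U_0\|\le\varepsilon\|\bm U_0\|\qquad\text{for all }\bm U_0\in\cH_n .
\]
The number of gates and $n'$ are $\poly(M,T,n,\log(1/\varepsilon))$.
\end{theorem}

Data supported in $\Omega$ with $\|\nabla\bm U_0\|\le k\|\bm U_0\|$ are within relative error $\varepsilon$ of $\cH_n$ for $n=\mathcal O(\log(Mk/\varepsilon))$. The cost is therefore polylogarithmic in the frequency. Amplitude amplification prepares the normalized solution with $\mathcal O(\|\bm U_0\|/\|\bm U(T)\|)$ uses of the circuit and of the initial state.

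\subsection{Block-encodings in continuous variables}

We design the algorithm on $L^2(\R^m)$ and discretize its gates afterwards. A unitary on $L^2(\R^m)$ and $\poly(N)$ qubits is \emph{implementable} if it and its inverse have the following property. For all $n_1$ and $\delta$, a circuit of size $\poly(N,n_1,\log(1/\delta))$ reproduces its action on $\cH_{n_1}$ to error $\delta$, with output in $\cH_{n_2}$ and work qubits reset up to this error, where
\begin{equation}\label{eq:growth}
n_2\le n_1+\poly(N,\log(1/\delta)).
\end{equation}
Since this growth is additive, a product of polynomially many implementable unitaries is implementable.

An operator $X$ is \emph{efficient} if, for every $\delta$, after enlarging $N$ by $\log(1/\delta)$, there are $\alpha\lesssim1$ and an implementable $\mathcal U$ with
\[
\|X-\alpha(\langle0|\otimes I)\,\mathcal U\,(|0\rangle\otimes I)\|\le\delta .
\]
We write $X=\Eff(s)$ if $X/s$ is efficient. Block matrices are encoded with an index register. All these notions are uniform: a single polynomial-time classical algorithm produces the circuits from the parameters. Real parameters must be computable to any precision in polynomial time. This holds for the geometric data below, which are algebraic numbers of bounded degree.

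\begin{lemma}\label{lem:rules}
\begin{itemize}
\item[(a)] The following are efficient: partial Fourier transforms; volume-preserving affine changes of variables with moderate coefficients; unitary dilations of one coordinate by $2^l$ with $|l|\lesssim1$; multiplication by the indicator of a half-space; and multiplication, in position or frequency, by a polynomial-time computable function of size $\lesssim1$ with moderate Lipschitz constant.
\item[(b)] Efficiency is preserved by adjoints, complex conjugation, sums of polynomially many terms and products of boundedly many factors. It is also preserved by direct sums controlled by polynomially many bits of additional variables.
\item[(c)] A product of polynomially many efficient contractions is efficient, with $\alpha=2$.
\item[(d)] Suppose that $\|Xx\|\gtrsim\|x\|$ on $(\ker X)^\perp$ and that $X$ is within $\theta\le1$ of an efficient operator. Then $X^+$ is within $\delta+\poly(N,\log(1/\delta))\sqrt\theta$ of an efficient operator, for every $\delta$.
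\end{itemize}
\end{lemma}

The proof is given in Section~\ref{sec:disc}.

\subsection{Local problems and weights}

Let $F\subset\overline\Omega$ be a face of the triangulation of codimension $m$. At a relative interior point of $F$, the tangent cone of $\Omega$ is $\R^{d-m}\times\cC_F$ in orthonormal coordinates. The simplices containing $F$ divide $\R^m$ into simplicial cones. Some of these form $\cC_F$, and they inherit the coefficients and boundary conditions. For other faces put $\cC_F=\emptyset$.

Let $G\subset\R^m$ be $\Omega$ or a cone $\R^l\times\cC_F$ with $l\ge0$. Let $H_D^1(G)$ consist of the $H^1$ functions that vanish on the Dirichlet part of the boundary. We study the forms
\begin{equation}\label{eq:form}
q(u,v)=\int_Ga\,(\nabla u\cdot\nabla\bar v+Vu\bar v)+\int_{\partial G}b\,u\bar v ,
\end{equation}
where $V$ is constant on cells, and $b$ is constant on facets and zero on the Dirichlet part. Unless stated otherwise,
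\begin{equation}\label{eq:signs}
\Im V\ge\eta>0,\qquad 0\le\Re b\le\Im b,\qquad k:=\max(\|V\|_\infty^{1/2},\|b\|_\infty).
\end{equation}
We use the unknown $w=\sqrt a\,u$ in the space $\cV=\sqrt a\,H_D^1(G)\subset L^2(\R^m)$, normed by $\|u\|_{H^1(G)}$. Define $P:\cV\to\cV^*$ by $\langle Pw,\sqrt a\,v\rangle=q(u,v)$. Then
\begin{equation}\label{eq:energy}
\eta\|w\|^2\le\Im\langle Pw,w\rangle,\qquad
\|\sqrt a\,\nabla u\|^2\le\Re\langle Pw,w\rangle+k^2\|w\|^2 .
\end{equation}
Hence $R=P^{-1}$ exists and $\|R\|_{\cV^*\to\cV}\lesssim1+(1+k^2)/\eta$. On $L^2(\R^m)$, it annihilates functions supported outside $G$.

A \emph{cut-off at scale $r$} is a real polynomial-time computable function $\phi$ with $|\nabla^l\phi|\lesssim r^{-l}$ for $0\le l\le3$. It is \emph{tangential} if its normal derivative vanishes on every facet. In that case, integration by parts on each cell produces no boundary terms, and gives
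\begin{equation}\label{eq:comm}
P\phi w=\phi Pw+\cT_\phi w,\qquad
\langle\cT_\phi w,\sqrt a\,v\rangle:=\int_G\sqrt a\,w\,(2\nabla\phi\cdot\nabla\bar v+\bar v\,\Delta\phi).
\end{equation}
Thus $\cT_\phi:L^2(\R^m)\to\cV^*$ has norm $\lesssim r^{-1}+r^{-2}$. On $H^1(\R^m)$ it equals $-(2\nabla\phi\cdot\nabla+\Delta\phi)$, which does not involve the medium.

Fix a radial $C^3$ function $0\le\beta\le1$, piecewise polynomial in $|x|^2$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put $\beta_r=\beta(\cdot/r)$. For powers of two $r$ and $K\ge1/r$, define
\begin{equation}\label{eq:weights}
\cB_r=\Big(\eta+\frac1{r^2}+\frac{\min(|D|,K)}r\Big)^{1/2},\qquad
\Lambda_r=\big(r^{-2}+|D|^2\big)^{1/2},\qquad \Pi=\beta(D/K).
\end{equation}
The half derivative in $\cB_r$ is chosen to measure energy flux. It lets us treat neighboring cells with very different wavenumbers in the same norm.

\begin{lemma}\label{lem:weights}
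Let $\phi$ be a cut-off at scale $r$ and $Q$ a convex polyhedron with boundedly many facets.
\begin{itemize}
\item[(a)] If $r\lesssim r'$, then $\cB_{r'}\phi\cB_r^{-1}$ is efficient.
\item[(b)] The operator $\cB_r^{-1}(2\nabla\phi\cdot\nabla+\Delta\phi)\Pi\cB_r^{-1}$ is efficient.
\item[(c)] The trace map $g\mapsto\one_{[0,r]}(x_1)\,(\Lambda_r^{-1}g)(0,x')$ is $\Eff(r)$. If $\eta\lesssim r^{-2}$, then $\cB_r\one_Q\Lambda_r^{-1}$ is efficient.
\item[(d)] For $u\in H^1(\R^m)$ and $\kappa\gtrsim1/r$,
\[
\|\cB_r\one_Qu\|^2\lesssim\eta\|\one_Qu\|^2+(\kappa r)^{-1}\big(\kappa^2\|u\|^2+\|\nabla u\|^2\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Split the identity into $\Pi_{1/r}=\beta(rD)$, the pieces $\Pi_\mu=\beta(D/\mu)-\beta(2D/\mu)$ for dyadic $1/r<\mu\le K$, and $\Pi_{2K}=I-\Pi$. There are $\lesssim1$ pieces. On the support of $\Pi_\mu$, the symbol of $\cB_r$ is within a constant factor of $b_\mu=(\eta+\mu/r)^{1/2}$. For $\mu\le K$ we have $\nabla\Pi_\mu=\Eff(\mu)$. For $\mu>1/r$ we have $\Pi_\mu=\sum_iX_i\partial_i$, where $X_i=\Pi_\mu\Delta^{-1}\partial_i=\Eff(1/\mu)$.

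(a) The multiplier $\cB_{r'}\cB_r^{-1}$ is efficient, so we may take $r'=r$. If $\mu\le\nu$, then $\Pi_\mu\phi\Pi_\nu=\Eff(1)$ and $b_\mu\le b_\nu$. If $\mu>\nu$, the product rule gives $\partial_i\circ\phi\Pi_\nu=\Eff(\nu)$. Hence $\Pi_\mu\phi\Pi_\nu=\Eff(\nu/\mu)$, while $b_\mu/b_\nu\le(\mu/\nu)^{1/2}$. Summing over $\mu,\nu$ proves the claim.

(b) The operator $\cT=2\nabla\phi\cdot\nabla+\Delta\phi$ is formally skew-adjoint, and $\cT\Pi_\nu=\Eff(\nu/r)$ for $\nu\le K$. For these $\nu$ it follows that $\Pi_\mu\cT\Pi_\nu=\Eff(\min(\mu,\nu)/r)$. Now use $\min(\mu,\nu)/r\le b_\mu b_\nu$.

(c) Regard $u=\Lambda_r^{-1}g$ as a function of $g$, so that $u=\Eff(r)$ and $\nabla u=\Eff(1)$. Let $u_0=u(0,x')$, and let $I_s=\one_{[0,s]}(x_1)$ for dyadic $s\le r$. With convolution in $x_1$,
\[
I_s(u-u_0)=I_s\big(I_s*(I_s\partial_1u)\big)=\Eff(s).
\]
Taking $s=r$ gives $I_ru_0=\Eff(r)$, which is the first claim. A unitary dilation sends $I_ru_0$ to $(r/s)^{1/2}I_su_0$. Therefore $I_su=\Eff(\sqrt{rs})$.

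For $\mu>1/r$ put $\vartheta=\min(1,\mu\operatorname{dist}(x,Q^c))$. Then
\begin{equation}\label{eq:slab}
\Pi_\mu\one_Qu=\Pi_\mu(\one_Q-\vartheta)u+\sum_iX_i(\vartheta\,\partial_iu+u\,\partial_i\vartheta).
\end{equation}
The functions $\one_Q-\vartheta$ and $\nabla\vartheta/\mu$ are bounded and piecewise affine. They are supported in slabs of width $1/\mu$ along the facets. Hence $\Pi_\mu\one_Qu=\Eff(\sqrt{r/\mu})$, and this also holds for $\mu=1/r$. Since $b_\mu\lesssim\sqrt{\mu/r}$, the second claim follows.

(d) Let $E=\kappa\|u\|^2+\kappa^{-1}\|\nabla u\|^2$. The one-dimensional trace inequality gives $\|I_su\|^2\le sE$. By \eqref{eq:slab}, $\mu\|\Pi_\mu\one_Qu\|^2\lesssim E$ for $\mu>\max(\kappa,1/r)$. For the other $\mu$ the same bound follows from $\mu\lesssim\kappa$. Sum over $\mu$.
\end{proof}

The next lemma solves problems in which waves are damped within about one wavelength. Write $J_ru=(u/r,\nabla u)$.

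\begin{lemma}\label{lem:elliptic}
Let $G$ be as above, with $r\lesssim1$ if $G=\Omega$.
\begin{itemize}
\item[(a)] Each $u\in H_D^1(G)$ has an extension $\tilde u\in H^1(\R^m)$ with $\|J_r\tilde u\|\lesssim\|J_ru\|_{L^2(G)}$. Moreover, for $w=\sqrt a\,u$ and $\kappa\gtrsim1/r$,
\begin{equation}\label{eq:trace}
\|\cB_rw\|^2\lesssim\eta\|w\|^2+(\kappa r)^{-1}\big(\kappa^2\|u\|_{L^2(G)}^2+\|\nabla u\|_{L^2(G)}^2\big).
\end{equation}
\item[(b)] In place of \eqref{eq:signs}, assume $|V|\lesssim r^{-2}$, $|b|\lesssim r^{-1}$ and $|q(u,u)|\gtrsim\|J_ru\|_{L^2(G)}^2$. Put $\mathcal Jw=\one_GJ_ru$. Then $\mathcal JR\mathcal J^*$ is efficient. If $\eta\lesssim r^{-2}$, so is $\cB_rR\cB_r$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct a map $Z$ from polynomially many copies of $L^2(\R^m)$ into $H^1(\R^m)$ with two properties. First, $J_rZ$ is efficient. Second, $Z$ followed by restriction maps onto $H_D^1(G)$, with a right inverse of norm $\lesssim1$ for the norm $\|J_ru\|_{L^2(G)}$.

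By (M2), a line in a generic direction close to $\bm e$ can enter a tangent cone but cannot leave it. A nonempty cone $G$ is therefore either $\R^m$ or, after a rotation, a set $\{x_m>f(x')\}$ with $f$ piecewise linear and $M$-Lipschitz. In the first case take $Z=\Lambda_r^{-1}$. In the second take
\[
Zg(x)=(\Lambda_r^{-1}g_\pm)(x',x_m-f(x')),
\]
where $g_\pm$ is the odd part of $g$ in $x_m$ for a Dirichlet boundary, and the even part otherwise. The change of variables is a linear shear on each of polynomially many simplicial cones in $x'$. Hence $J_rZ$ is efficient. Reflection gives the right inverse.

For $G=\Omega$, use the cut-offs $\chi_j,\psi_j$ constructed at the start of Section~\ref{sec:abstract}. Set $Z(g_j)_j=\sum_{j\ge1}\psi_jZ_jg_j$, where $Z_j$ belongs to the tangent cone at the center of patch $j$. The decomposition $u=\sum_{j\ge1}\chi_ju$ gives the right inverse.

This proves the extension property. Extending at scale $1/\kappa$ and applying Lemma~\ref{lem:weights}(d) to each cell gives \eqref{eq:trace}.

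For (b), define $\mathcal Q$ by $\langle\mathcal Qg,g'\rangle=q(Zg,Zg')$. Its volume terms are efficient. Since $Z=\Lambda_r^{-1}(\Lambda_r^{-1}J_r^*)(J_rZ)$, Lemma~\ref{lem:weights}(c) applies with $Z$ in place of $\Lambda_r^{-1}$. The integral over a facet is $r^{-1}$ times the inner product of two traces restricted to that facet. It is thus $\Eff(r)$, and $\mathcal Q$ is efficient. Coercivity and the bound on the right inverse show that $\mathcal Q$ is bounded below by $1/\poly(N)$ on the orthogonal complement of its kernel. Finally,
\[
R=(\sqrt a\,\one_GZ)\,\mathcal Q^+\,(\sqrt a\,\one_GZ)^* .
\]
Both claims follow from Lemmas~\ref{lem:rules}(d) and~\ref{lem:weights}(c).
\end{proof}

\subsection{An abstract complexity analysis}\label{sec:abstract}

From now on $G$ is $\Omega$ or a nonempty cone $\cC_F\subset\R^m$ with $m\ge1$. A \emph{patch} is a ball $B(x_j,r_j)$ of dyadic radius such that, in $B(x_j,10r_j)$, the triangulation coincides with its tangent cone at $x_j$.

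The set $\overline\Omega$ is covered by polynomially many patches with $1\lesssim r_j\le1$. Indeed, let $\lambda(y)$ be the least nonzero barycentric coordinate of $y$. Barycentric coordinates are $M$-Lipschitz, so $y$ is the center of a patch whose radius is within a factor two of $\lambda(y)/(200M)$. Take $\theta=1/(CM^2)$ with $C$ large and $1/\theta$ an integer. For any $x$, one of the intervals $(\theta^{i+1},\theta^i]$, $1\le i\le d+2$, contains no barycentric coordinate of $x$. Set the coordinates below it to zero, round the others to multiples of $\theta^{d+3}$, and adjust the largest so that the sum is one. The resulting point $y$ has $\lambda(y)\ge\theta^i$ and $|x-y|=\mathcal O(M\theta^{i+1})$, so its patch contains $x$. There are polynomially many such $y$.

The same argument, with the linear coordinates of the simplicial cones, covers the whole shell $\{1\le|x|\le2\}\subset\R^m$ by polynomially many patches with $1\lesssim r_j\le|x_j|/100$. For $G=\cC_F$, let $\varrho\in[1/k,2/k)$ be dyadic. We use the \emph{central patch} $B(0,\varrho)$ and scaled copies of the shell cover for $\varrho\le|x|\le K^2$. We always take $K\ge1/\eta$ and $K\ge1/r_j$ for all $j$.

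Number the patches from $1$, put $\beta^{(j)}=\beta_{r_j}(\cdot-x_j)$, and define
\[
\chi_j=\beta^{(j)}\prod_{1\le i<j}(1-\beta^{(i)}),\qquad
\psi_j=\beta_{2r_j}(\cdot-x_j),\qquad
\tilde\psi_j=\beta_{4r_j}(\cdot-x_j).
\]
Add an exterior index $0$ with $\chi_0=\prod_{i\ge1}(1-\beta^{(i)})$ and $\tilde\psi_0=1$. For $G=\Omega$, take $r_0=1$ and $\psi_0=1$. For a cone, take $r_0=K^2$ and $\psi_0=1-\beta_{r_0/2}$. Then
\[
\sum_{j\ge0}\chi_j=1,\qquad \psi_j\chi_j=\chi_j,\qquad \tilde\psi_j\psi_j=\psi_j .
\]
If the supports of $\psi_i$ and $\psi_j$ meet, then $r_i\lesssim r_j\lesssim r_i$. Thus $\chi_j$ and $\psi_j$ are cut-offs at scale $r_j$. They are tangential, because every facet that meets the support of one of the radial functions lies in a hyperplane through its center. Write $B_j=\cB_{r_j}$.

For $j\ge1$, let $P_j$ be the operator on the tangent cone $G_j$ at $x_j$. Write $x-x_j=(y,x_\perp)$, where $y$ runs along the face through $x_j$. For the central patch there is no variable $y$. Define
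\begin{equation}\label{eq:local}
W_j=\frac1{r_j^2}+\frac{\min(|D_y|,K)}{r_j},\qquad
R_j=(P_j+\ii W_j)^{-1},\qquad \Psi_j=\beta_{4r_j}(x_\perp).
\end{equation}
The absorption $W_j$ commutes with $\Psi_j$ and with $\one_{G_j}$, and $0\le W_j\le B_j^2$. Put $W_0=0$, $R_0=R$ and $\Psi_0=1$. We require two conditions.
\begin{itemize}
\item[\textbf{(H1)}] The local operators $\cG_j=B_j\Psi_jR_j\Psi_jB_j$ are efficient for $j\ge1$.
\item[\textbf{(H2)}] The bound $\|B_i\tilde\psi_iR\tilde\psi_jB_j\|\lesssim1$ holds for all $i,j\ge0$.
\end{itemize}
Condition (H2) is only a norm bound. The next theorem turns it into an algorithm.

\begin{theorem}\label{thm:glue}
Suppose that (H1) and (H2) hold for all $K$ as above. Let $Y=\sqrt\eta\,I$ if $G=\Omega$, and let $Y=\cB_r\beta_r$ with $r\ge\eta^{-1/2}$ if $G$ is a cone. Then $YRY^*$ is efficient.
\end{theorem}

\begin{proof}
The weight for a given $K$ is the weight for a larger $K$ times an efficient multiplier. We may therefore enlarge $K$, and we fix it at the end. Put $H=2+k+1/\eta$, so that $1/r_j\lesssim H$.

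\emph{Step 1: two identities.} Define bounded operators on $L^2(\R^m)$ by
\[
E_jw=\chi_jw-R_j(\cT_{\chi_j}+\ii W_j\chi_j)w .
\]
The problems $P$ and $P_j$ agree near the support of $\psi_j$, so \eqref{eq:comm} gives
\begin{equation}\label{eq:id1}
E_jw=R_j\chi_jPw,\qquad w\in\cV .
\end{equation}
Consequently $P\psi_jE_jw=\chi_jPw+(\cT_{\psi_j}-\ii\psi_jW_j)E_jw$. Summing over $j$ and applying $R$, we obtain
\begin{equation}\label{eq:id2}
w=\sum_j\big[\psi_j-R(\cT_{\psi_j}-\ii\psi_jW_j)\big]\Psi_jE_jw .
\end{equation}
We could insert $\Psi_j$ because it commutes with $W_j$ and equals one on the support of $\psi_j$. By density, \eqref{eq:id2} holds on $L^2(G)$. If $w$ vanishes on $G$, then $E_jw=\chi_jw$ and all terms containing $R$ vanish. Hence \eqref{eq:id2} holds on all of $L^2(\R^m)$.

\emph{Step 2: high frequencies.} We have $\|(I-\Pi)B_j^{-1}\|\le(r_j/K)^{1/2}$. Combine this with the bounds on $\cT_\phi$ and $R$ stated after \eqref{eq:comm} and \eqref{eq:energy}. The latter also holds for $R_j$, since $W_j\ge0$. With \eqref{eq:trace} and Lemma~\ref{lem:weights}(a), we get
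\begin{equation}\label{eq:high}
\|B_j\Psi_jR_j\cT_{\chi_j}(I-\Pi)B_j^{-1}\|
+\|B_i\chi_iR\cT_{\psi_j}(I-\Pi)B_j^{-1}\|\lesssim H^CK^{-1/2}
\end{equation}
for an absolute constant $C$. The operator $B_0R\cT_{\chi_0}B_0^{-1}$ obeys the same bound. For $G=\Omega$ it is zero, since $\chi_0$ vanishes on $\Omega$. For a cone, $\eta\le B_0^2\le3\eta$ and $\|\cT_{\chi_0}\|_{L^2\to\cV^*}\lesssim K^{-2}$. We take $K\ge H^{2C}$.

\emph{Step 3: a well-conditioned system.} Define
\[
\mathbf Ew=(B_j\Psi_jE_jw)_j,\qquad
\mathbf S\bm z=\sum_j\psi_jB_j^{-1}z_j,\qquad \mathbf L=\mathbf E\mathbf S .
\]
Apply $B_i\chi_i$ to \eqref{eq:id2}. The coefficient of $(\mathbf Ew)_j$ is, up to a term bounded in \eqref{eq:high},
\[
B_i\chi_i\psi_jB_j^{-1}
-(B_i\chi_iB_i^{-1})\,(B_i\tilde\psi_iR\tilde\psi_jB_j)\,
B_j^{-1}(\cT_{\psi_j}\Pi-\ii\psi_jW_j)B_j^{-1}.
\]
This has norm $\lesssim1$ by (H2), Lemma~\ref{lem:weights}(a,b) and $W_j\le B_j^2$. Hence the vector $\bm z(w)=(B_i\chi_iw)_i$ satisfies
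\begin{equation}\label{eq:lower}
\mathbf S\bm z(w)=w,\qquad \|\bm z(w)\|\lesssim\|\mathbf Ew\| .
\end{equation}
Let $\bm z\perp\ker\mathbf L$ and $w=\mathbf S\bm z$. Then $\bm z-\bm z(w)\in\ker\mathbf L$, and so $\|\bm z\|\le\|\bm z(w)\|\lesssim\|\mathbf L\bm z\|$.

\emph{Step 4: implementation.} The block $\mathbf L_{ji}$ vanishes unless the supports of $\chi_j$ and $\psi_i$ meet. If they do, then up to an error $\lesssim H^CK^{-1/2}$ it equals
\[
\Big[B_j\chi_jB_j^{-1}-\cG_j\,B_j^{-1}(\cT_{\chi_j}\Pi+\ii W_j\chi_j)B_j^{-1}\Big]\,B_j\psi_iB_i^{-1},
\]
where the term with $\cG_j$ is omitted for $j=0$. This is efficient by (H1) and Lemma~\ref{lem:weights}.

The operators $Y\psi_jB_j^{-1}$ and $Y\chi_jB_j^{-1}$ are efficient too. For $G=\Omega$ this follows from $B_j\ge\sqrt\eta$. For a cone, take $K^2\ge8r$. Then these operators vanish unless $j\ge1$ and $r_j\lesssim r$, and Lemma~\ref{lem:weights}(a) applies.

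Let $w=RY^*g$. By \eqref{eq:id1}, $\mathbf Ew=\mathbf Fg$, where $\mathbf F_0=0$ and $\mathbf F_j=\cG_j(Y\chi_jB_j^{-1})^*$ is efficient. By \eqref{eq:lower}, $\mathbf S$ is onto and $\mathbf E$ is injective. Therefore
\[
YRY^*=(Y\mathbf S)\,\mathbf L^+\,\mathbf F .
\]
Lemma~\ref{lem:rules}(d) implements the right side to error $\delta+\poly(N,\log K,\log(1/\delta))H^{C/2}K^{-1/4}$. Since $H$ does not depend on $K$, a choice $\log K=\poly(N,\log(1/\delta))$ makes this at most $2\delta$.
\end{proof}

\section{Establishing the polylogarithmic frequency dependence}\label{sec:polylog}

\subsection{The conical problems}

The analytic input is the following estimate, which is proved in Section~\ref{sec:smooth}.

\begin{theorem}\label{thm:smooth}
Condition (H2) holds on every cone $\cC_F$, for all coefficients satisfying \eqref{eq:signs}.
\end{theorem}

\begin{theorem}\label{thm:cone}
On every cone $\cC_F$, under \eqref{eq:signs}, the operator $\cB_r\beta_rR\beta_r\cB_r$ is efficient for $r\ge\eta^{-1/2}$. Moreover, (H1) holds for $G=\Omega$.
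\end{theorem}

\begin{proof}
We argue by induction on the dimension $m$ of the cone. For an empty cone the operator is zero. For $m=0$ it is the number $(\eta+r^{-2})/V$, whose modulus is at most $2$. For $m\ge1$, Theorems~\ref{thm:glue} and~\ref{thm:smooth} reduce the claim to (H1).

On the central patch the potential is $V+\ii\varrho^{-2}$, and $k\le2/\varrho$. By \eqref{eq:energy} the form is coercive at scale $\varrho$. Since $\eta\le k^2$, Lemmas~\ref{lem:elliptic}(b) and~\ref{lem:weights}(a) give (H1) for this patch.

On any other patch, $G_j=\R^l\times\cC_{F'}$ with $l\ge1$. A Fourier transform in $y$ turns $R_j$ into a family $R(\xi)$ of solution operators on $\cC_{F'}$, with parameters
\[
V'=V+|\xi|^2+\ii W_j(\xi),\qquad \eta'=\eta+W_j(\xi)\ge r_j^{-2}.
\]
Let $Y(\xi)=\cB'_{4r_j}\beta_{4r_j}$, where $\cB'$ is the weight in $x_\perp$ formed with $\eta'$. The function $\min(|\cdot|,K)$ is subadditive, so the symbol of $B_j$ is at most twice that of $\cB'_{4r_j}$. Up to efficient Fourier multipliers on both sides, $\cG_j$ is thus the direct integral of $Y(\xi)R(\xi)Y(\xi)^*$.

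These operators are uniformly efficient for moderate $\xi$, by induction. The norms $\|Y(\xi)\|$ have a common moderate bound, and $\|R(\xi)\|\le(|\xi|^2-k^2)^{-1}$ for $|\xi|>k$. Hence the fibers have norm at most $\delta$ outside a ball of moderate radius. Inside this ball they are Lipschitz in $\xi$ with a moderate constant, by the resolvent identity. We may therefore round $\xi$ to polynomially many bits and apply Lemma~\ref{lem:rules}(b). This proves (H1) and closes the induction.

Once all cones are treated, the same argument applies to every patch of $\Omega$, including those with $l=0$.
\end{proof}

\subsection{The resolvent}

\begin{theorem}\label{thm:res}
Let $z=\sigma+\ii\omega$ be moderate, with $\sigma\gtrsim1$. Then $\sigma(z-A)^{-1}$ is efficient.
\end{theorem}

\begin{proof}
Take $aV=\rho z^2+\gamma z$ and $b=\zeta z$ in \eqref{eq:form}. The solution of $(z-A)\bm U=(f_0,\bm f)$ is
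\[
\bm U=\Big(\sqrt\rho\,p,\ \frac{\sqrt a\,\nabla p+\bm f}z\Big),\qquad
q(p,v)=\int_\Omega\big(z\sqrt\rho\,f_0\bar v-\sqrt a\,\bm f\cdot\nabla\bar v\big).
\]
Define $\mathcal J$ as in Lemma~\ref{lem:elliptic}, with $r$ within a factor two of $1/|z|$. It suffices to show that $(\sigma/|z|)\mathcal JR\mathcal J^*$ is efficient. Note that $|V|\lesssim|z|^2$ and $|b|\lesssim|z|$.

If $|\omega|\le\sigma$, then
\[
|q(u,u)|\ge|z|\Re\frac{q(u,u)}z\ge\frac\sigma{|z|}\int_\Omega\big(a|\nabla u|^2+\rho|z|^2|u|^2\big),
\]
and Lemma~\ref{lem:elliptic}(b) applies.

By complex conjugation, it remains to treat $\omega>\sigma$. Now \eqref{eq:signs} holds with $\eta=\sigma\omega/M^2\gtrsim|z|$. Use \eqref{eq:trace} at scale $r_0=1$ with $\kappa=|z|$, and then \eqref{eq:energy}. This gives
\[
\|B_0w\|^2\lesssim|\langle Pw,w\rangle|,\qquad\text{hence}\qquad\|B_0RB_0\|\lesssim1 .
\]
All patch radii satisfy $1\lesssim r_j\le1$, so (H2) follows from Lemma~\ref{lem:weights}(a). By Theorems~\ref{thm:cone} and~\ref{thm:glue}, $\eta R$ is efficient, and so is $\sigma|z|R$.

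To recover the derivatives, put $R'=(P+\ii|z|^2)^{-1}$. Its form is coercive by \eqref{eq:energy}. Lemma~\ref{lem:elliptic}(b) shows that $\mathcal JR'\mathcal J^*$, $|z|\mathcal JR'$ and $|z|R'\mathcal J^*$ are efficient. The identity
\[
R=R'+\ii|z|^2R'R'-|z|^4R'RR'
\]
completes the proof.
\end{proof}

\begin{corollary}[Helmholtz equation]\label{cor:helm}
Let $k\ge2$, and suppose that $\|(\ii k-A)^{-1}\|\le C_k$ with $C_k$ given. Then the Helmholtz solution operator $(\ii k-A)^{-1}$ can be block-encoded on $\cH_n$ to error $\varepsilon$, with normalization and gate count $\poly(M,C_k,n,\log k,\log(1/\varepsilon))$.
\end{corollary}

\begin{proof}
Enlarge $N$ to bound $C_k$. The operator $X=(1+\ii k-A)^{-1}$ is efficient, and $(I-X)^{-1}=I+(\ii k-A)^{-1}$. Apply Lemma~\ref{lem:rules}(d).
\end{proof}

\subsection{Main proof of Theorem \ref{thm:main}}

Add time as a continuous variable. For $\tau=2^{-l}T$, divide $[0,T]$ at the points
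\[
0,\ \tau,\ 2\tau,\ 4\tau,\ \dots,\ T/2,\ \dots,\ T-2\tau,\ T-\tau,\ T
\]
into intervals $I_0,\dots,I_L$, where $L<2l$. Define $\mathcal K_i:L^2(I_i;L^2)\to L^2(I_{i+1};L^2)$ by
\[
(\mathcal K_ig)(t)=\frac1{\sqrt{|I_i||I_{i+1}|}}\int_{I_i}\e^{(t-s)A}(1-\tau A)^{-1}g(s)\dd s .
\]
It is a contraction by the Cauchy--Schwarz inequality.

Let $\sigma=1/|I_i|\ge1/T$, and let $t_i$ be the left endpoint of $I_i$. Up to the bounded factors $\one_{I_i}\e^{-\sigma(s-t_i)}$, $\one_{I_{i+1}}\e^{\sigma(t-t_i)}$ and $(|I_i|/|I_{i+1}|)^{1/2}$, the map $\mathcal K_i$ is the Fourier multiplier in time with symbol
\[
\sigma(\sigma+\ii\omega-A)^{-1}(1-\tau A)^{-1}.
\]
By the resolvent identity, this symbol has a moderate Lipschitz constant and norm at most $2/(\tau|\omega|)$. We may thus truncate and round $\omega$. Theorem~\ref{thm:res} and Lemma~\ref{lem:rules}(b) show that $\mathcal K_i$ is efficient. By Lemma~\ref{lem:rules}(c), $\mathcal K_{L-1}\cdots\mathcal K_0$ is efficient with normalization $2$.

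Prepare the time register in the state $\tau^{-1/2}\one_{I_0}$, apply this product, and project onto $\tau^{-1/2}\one_{I_L}$. On a fine grid both states are, to any required accuracy, uniform superpositions over intervals of integers. By the semigroup law, the resulting operator is the contraction
\[
\mathcal S_\tau=\frac1{\tau^2}\int_{I_L}\int_{I_0}\e^{(t-s)A}(1-\tau A)^{-L}\dd s\dd t .
\]
For $\bm U$ in the domain of $A$ we have $\|(\mathcal S_\tau-\e^{TA})\bm U\|\le(L+2)\tau\|A\bm U\|$.

Let $\bm U_0\in\cH_n$ be a unit vector. Let $\Sigma$ be the union of the grid hyperplanes and the hyperplanes containing facets. Multiply $\one_\Omega\bm U_0$ by a $1/s$-Lipschitz function with values in $[0,1]$ that is zero within distance $s$ of $\Sigma$ and one beyond distance $2s$. The result $\bm U$ lies in the domain of $A$. Since $\bm U_0$ is constant on each cube,
\[
\|\bm U-\one_\Omega\bm U_0\|^2\lesssim2^ns,\qquad\|A\bm U\|\lesssim1/s .
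\]
Choose first $s$ and then $\tau$, with $1/s$ and $1/\tau$ moderate, so that $\|(\mathcal S_\tau-\e^{TA})\bm U_0\|\le\varepsilon/2$ for all such $\bm U_0$. Implementing $\mathcal S_\tau$ on $\cH_n$ to error $\varepsilon/2$ proves the theorem. \qed

\section{BQP-completeness in the plane}\label{sec:bqp}

Fix a nonnegative piecewise polynomial $g\in C^3(\R)$, supported in $[-1/2,1/2]$, with $\|g\|=1$. A \emph{packet} with center $c$, orthonormal frame $(\bm d,\bm d^\perp)$, wavenumber $k$ and profile $f$ is the field
\begin{equation}\label{eq:packet}
\bm U(x)=\tfrac1{\sqrt2}(1,-\bm d)\,\e^{\ii ks}g(s)f(y),\qquad
s=(x-c)\cdot\bm d,\quad y=(x-c)\cdot\bm d^\perp .
\end{equation}
An instance of \textsc{Polygon Wave} consists of a planar polyhedral medium, a time $T$, and an initial packet in $\Omega$ with $f(y)=\ell^{-1/2}g(y/\ell)$. Upper bounds for $M$ and $T$ are written in unary. All other numbers, including $k$ and $\ell$, are written in binary. The task is to decide whether the energy in $\{x_2>0\}$ at time $T$ is at least $2/3$ or at most $1/3$, given that one of these holds.

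\begin{theorem}\label{thm:bqp}
\textsc{Polygon Wave} is complete for promise-BQP. It remains so for a simple polygon with Dirichlet walls, no damping, and two materials separated by one straight line.
\end{theorem}

\begin{proof}
For membership, prepare $g(s)f(y)$ on a grid by successive conditional rotations \cite{GR}. This is possible because the integrals of $g^2$ are explicit. Apply the phase and the rigid motion, and then the circuit of Theorem~\ref{thm:main}. The probability of finding the ancillas in $|0\rangle$ and $x_2>0$ is one quarter of the energy in question, up to $\mathcal O(\varepsilon)$.

For hardness, consider a circuit of $L$ Hadamard, $\pi/8$ and controlled-$Z$ gates on $q\le L$ qubits. Assume its acceptance probability is at least $0.9$ or at most $0.1$. Let $B=CL$, where $C$ is a large even constant, and put
\[
k=B^{2q+3},\qquad \ell=B^{-q-1},\qquad
f_{\bm b}(y)=\ell^{-1/2}g\Big(\frac1\ell\Big(y-\sum_{j=0}^{q-1}b_jB^{j-q}\Big)\Big),\quad\bm b\in\{0,1\}^q .
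\]
These profiles have disjoint supports. Every unit vector in their span has $H^1$ norm $\mathcal O(B^{q+1})$ and $H^2$ norm $\mathcal O(B^{2q+2})$. The error bounds below refer to such profiles.

\emph{The medium.} Take a channel $|x_2|<100$ with $\rho=a=4$ for $x_2>0$ and $\rho=a=1$ for $x_2<0$. In each layer, $\bm U=(U_0,\bm U')$ solves the free system $\partial_tU_0=\nabla\cdot\bm U'$, $\partial_t\bm U'=\nabla U_0$. We follow two packets whose centers and frames are mirror images in $x_2=0$. They start at heights $\pm5$ with directions $(3/5,\pm4/5)$, and have profiles $f_+$ and $f_-$. Frames are carried along by the reflections.

In one \emph{stage}, of duration $250$, each packet bounces off its wall and then meets the interface. The part of the upper wall within horizontal distance $40$ of the point of impact is a straight mirror, which we raise or tilt slightly. Consecutive mirrors are joined by straight segments.

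\emph{Free motion.} Write a wave vector as $k\bm d+\xi$. Its direction is $\bm d+\mathcal O(|\xi|/k)$, and its length is $k+\bm d\cdot\xi+\mathcal O(|\xi|^2/k)$. By Plancherel's theorem, free evolution for a bounded time $t$ translates the packet by $t\bm d$, with error $\mathcal O(\|f\|_{H^2}/k)=\mathcal O(1/B)$.

\emph{Reflections.} Divide a stage into $20$ steps of duration $25/2$. At the start of each step, replace the solution by the ideal pair of packets. The evolution is unitary, so the errors add. During a step, each packet influences only a disc of radius $14$. This disc meets at most one of the walls or the interface, and only in a straight piece. The method of images is therefore exact.

Let $\mathsf R$ denote the reflection of fields in the relevant line. At a wall the solution is $\bm F-\mathsf R\bm F$, where $\bm F$ is the free solution. At the interface, let $\bm F_\pm$ be the free solutions starting in the two layers. The solution is
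\[
\bm F_++\tfrac35\mathsf R\bm F_++\tfrac45\bm F_-\quad(x_2>0),\qquad
\bm F_--\tfrac35\mathsf R\bm F_-+\tfrac45\bm F_+\quad(x_2<0),
\]
as one checks from the continuity of $U_0/\sqrt a$ and $\sqrt a\,U'_2$. The interface thus acts on $(f_+,f_-)$ by
\[
\mathsf H=\frac15\begin{pmatrix}3&4\\4&-3\end{pmatrix},\qquad\mathsf H^2=I .
\]

\emph{Moving a mirror.} Raising the mirror by $t=\mathcal O(1/B)$ translates the reflected packet by $(0,2t)$. This shifts the profile by $\pm6t/5$ and multiplies it by $\e^{8\ii kt/5}$. The shift of $g$ causes an error $\mathcal O(1/B)$. Changing $t$ by $\mathcal O(1/k)$ sets the phase to any value, and otherwise changes the profile by $\mathcal O(1/B)$.

Tilting the mirror by the angle $\lambda/(2k)$ about the point of impact rotates the packet by $\lambda/k$. This multiplies the profile by $\e^{\pm\ii\lambda y}$, with error $\mathcal O((\lambda^2+|\lambda|\|f\|_{H^1})/k)$. For $|\lambda|\le\pi B^q$ the error is $\mathcal O(1/B)$. All signs are known from the frame.

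Up to a global sign and an error $\mathcal O(1/B)$, one stage therefore applies $\mathsf H\operatorname{diag}(X,I)$. Here $X$ is, at our choice, a scalar phase, a shift by $\pm B^{j-q}$, or multiplication by $\exp(\ii\pi B^{q-j}y)$. A further stage with $X=I$ removes the factor $\mathsf H$.

\emph{Gates.} Regard the layer as a qubit, with the upper layer as $|1\rangle$. Phase gates and their conjugates by $\mathsf H$ are rotations about two fixed non-parallel axes. Hence the Hadamard and $\pi/8$ gates on the layer take boundedly many stages, up to a global phase. Since $B$ is even,
\[
\exp(\ii\pi B^{q-j}y)=(-1)^{b_j}+\mathcal O(1/B)\qquad\text{on the support of }f_{\bm b}.
\]
This gives a controlled-$Z$ gate between the layer and the digit $b_j$.

Suppose the layer is in the state $|0\rangle$. Two Hadamard gates and this controlled-$Z$ gate copy $b_j$ into the layer. A shift of the upper profile by $-B^{j-q}$ then clears the digit. Qubit $j$ now sits in the layer. We apply a one-qubit gate, or a controlled-$Z$ gate with another digit, and move it back by reversing the two operations. Throughout, the ideal profiles remain in the span of the $f_{\bm b}$.

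Start with the single packet $f_-=f_{\bm0}$, simulate the circuit, and move its output qubit into the layer. This takes $\mathcal O(L)$ stages. The energy in the upper layer equals the acceptance probability up to $\mathcal O(L/B)$, which is below $0.1$ for large $C$.

Finally, close the channel at distance $100$ beyond both ends of the path. Round the mirror endpoints to multiples of $k^{-2}$, which adds an error $\mathcal O(1/k)$ per stage. Vertical lines through the vertices, together with the walls and the interface, cut a surrounding box into nearly rectangular pieces. Splitting these into triangles gives (M1)--(M3) with $M=\mathcal O(L)$. Also $T=\mathcal O(L)$, and all numbers have $\mathcal O(q\log B)$ bits. The reduction runs in polynomial time.
\end{proof}

\section{Smoothing and error estimates}\label{sec:est}

\subsection{Main proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

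On $L^2(\R^m)$ define, with $r$ dyadic,
\[
\|w\|_X=\sqrt\eta\,\|w\|+\max_{\varrho\le r\le K^2}\|\cB_r\beta_rw\|,\qquad
\|f\|_*=\sup_{w\ne0}\frac{|\langle f,w\rangle|}{\|w\|_X}.
\]
Let $\phi$ be a cut-off at a scale $r\gtrsim\varrho$, supported where $|x|\lesssim r$. Then
\begin{equation}\label{eq:Xcontrol}
\|\cB_r\phi w\|\lesssim\|w\|_X .
\end{equation}
Indeed, write $\phi=\phi\beta_{r'}$ with $r'\ge\varrho$ dyadic and $r\le r'\lesssim r$, and use Lemma~\ref{lem:weights}(a). If $r'>K^2$, use $\cB_{r'}^2\le3\eta$.

It follows that $\|B_j\tilde\psi_jw\|\lesssim\|w\|_X$ for $j\ge1$. The same holds for $j=0$, since $B_0^2\le3\eta$. By duality, (H2) will follow from
\begin{equation}\label{eq:goal}
\|Rf\|_X\lesssim\|f\|_*,\qquad f\in L^2(\R^m).
\end{equation}
Let $w=\sqrt a\,u=Rf$ and $\Phi=\|f\|_*\|w\|_X$. Taking the imaginary part of $q(u,u)$ and using \eqref{eq:signs} and \eqref{eq:energy}, we find
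\begin{equation}\label{eq:diss}
\int_Ga\Im V|u|^2+\int_{\partial G}|b||u|^2\lesssim\Phi,\qquad
\|\nabla u\|^2\lesssim\Phi/h_0 ,
\end{equation}
where $h_0$ is the largest power of two not exceeding $(2+k^2/\eta)^{-1}$. Norms of $u$ and its derivatives are taken over $G$.

\emph{Step 1: the gradient decorrelates under dilation.} Put $u_t(x)=u(\e^tx)$ for $|t|\le1$. The cone, its boundary conditions and $a,V,b$ are invariant under dilations. By \eqref{eq:Xcontrol} and a change of variables, $\|w_t\|_X\lesssim\|w\|_X$. Hence $|q(u,u_t)|=|\langle f,w_t\rangle|\lesssim\Phi$.

Let $c(t)=\int_Ga\nabla u\cdot\nabla\bar u_t$. Changing variables in $q(u,u_{-t})$ gives the identity
\[
q(u,u_t)-\e^{-mt}\,\overline{q(u,u_{-t})}
=(1-\e^{-2t})\,c(t)+2\ii\int_Ga\Im V\,u\bar u_t+\int_{\partial G}(b-\e^{-t}\bar b)\,u\bar u_t .
\]
The real part of $V$ has cancelled. The last two integrals are $\lesssim\Phi$ by \eqref{eq:diss} and the Cauchy--Schwarz inequality. Together with the gradient bound in \eqref{eq:diss}, this yields
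\begin{equation}\label{eq:corr}
|c(t)|\lesssim\Phi\min(1/h_0,1/|t|).
\end{equation}

\emph{Step 2: averaging.} For dyadic $h_0\le h\le1$, let $u^h=h^{-1}\int_0^hu_t\dd t$. We have
\[
\int_Ga\nabla u_t\cdot\nabla\bar u_{t'}=\e^{(2-m)t}c(t'-t).
\]
Integrating \eqref{eq:corr} and using $\log(1/h_0)\lesssim1$ gives $h\|\nabla u^h\|^2\lesssim\Phi$. Moreover,
\[
u^{2h}-u^h=\frac12\int_0^h(x\cdot\nabla u^h)_t\dd t,
\qquad\text{so}\qquad
\big\||x|^{-1}(u^{2h}-u^h)\big\|\lesssim h\|\nabla u^h\| .
\]
In the same way, $\||x|^{-1}(u-u^{h_0})\|\lesssim h_0\|\nabla u\|$. Thus $u$ is the sum of $u^1$ and the $\lesssim1$ differences $u-u^{h_0}$ and $u^h-u^{2h}$, $h_0\le h\le1/2$. Each difference $v$ satisfies, for its value of $h$,
\begin{equation}\label{eq:pieces}
\eta\|v\|^2+h\|\nabla v\|^2+h^{-1}\big\||x|^{-1}v\big\|^2\lesssim\Phi .
\end{equation}
Apply \eqref{eq:trace} to $\beta_rv$ with $\kappa=1/(rh)$. Since $|x|\le2r$ on the support of $\beta_r$, the right side is bounded by the left side of \eqref{eq:pieces}. Therefore
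\[
\|\cB_r\beta_r\sqrt a\,v\|^2\lesssim\Phi .
\]

\emph{Step 3: the remaining average.} We know that $\eta\|u^1\|^2+\|\nabla u^1\|^2\lesssim\Phi$. By \eqref{eq:trace} with $\kappa=1/r$, it remains to bound $r^{-2}\|u^1\|^2_{L^2(|x|\le2r)}$.

Let $m\ge2$. Extend $u^1$ by Lemma~\ref{lem:elliptic}(a) at scale $\eta^{-1/2}$, and split the extension at frequency $1/r$. The high part has squared norm $\lesssim r^2\Phi$. The squared supremum of the low part is
\[
\lesssim\Phi\int_{|\xi|\le1/r}\frac{\mathrm d\xi}{\eta+|\xi|^2}\lesssim r^{2-m}\Phi ,
\]
where a logarithm has been absorbed if $m=2$. The required quantity is thus $\lesssim\Phi$.

Let $m=1$, so that $G$ is a line or a half-line. From $|u^1(x)|\le|u(0)|+|x|^{1/2}\|\nabla u^1\|$ and $r\ge1/k$, the required quantity is $\lesssim\Phi+k|u(0)|^2$. At a Dirichlet endpoint $u(0)=0$. Otherwise, on each half-line contained in $G$ let $\kappa_\pm=\sqrt{V_\pm}$, taken in the open first quadrant, and put $\varphi(x)=\e^{-\kappa_\pm|x|}$. Integration by parts gives
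\[
q(u,\bar\varphi)=\Big(b+\sum_\pm a_\pm\kappa_\pm\Big)u(0),
\]
with $b=0$ if $G$ is the whole line. All terms in the bracket lie in the closed first quadrant, so its modulus is $\gtrsim k$.

Since $\eta\le2\Re\kappa_\pm\Im\kappa_\pm$, we have $\eta\|\varphi\|^2\le2k$. Also $|\varphi|\le1$ and $|\varphi'|\le k$. Applying \eqref{eq:trace} to $\beta_r\bar\varphi$ with $\kappa=k$ gives $\|\sqrt a\,\bar\varphi\|_X^2\lesssim k$. Hence $k|u(0)|^2\lesssim\|f\|_*^2$.

In every dimension we have now shown that
\[
\|w\|_X^2\lesssim\|f\|_*\|w\|_X+\|f\|_*^2 .
\]
This implies \eqref{eq:goal}. \qed

\subsection{Error estimate of the discretization}\label{sec:disc}

We prove Lemma~\ref{lem:rules}. The inclusion $\cH_{n_1}\subset\cH_{n_2}$ is implemented exactly by Hadamard gates on the new low bits and sign extension on the new high bits. Running this circuit backwards removes the extra qubits from a state that is close to the smaller space.

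\emph{Part (a).} Dyadic dilations, signed permutations of the coordinates and reading the sign of a coordinate are exact on the grids. A Lipschitz function of modulus at most $1/2$ is an entry of a Lipschitz family of $2\times2$ unitaries. Refine the grid as allowed by \eqref{eq:growth}, and evaluate this family at the cell centers.

By Gaussian elimination with pivoting, a volume-preserving affine map factors into boundedly many signed permutations, shears and translations, with moderate coefficients. On a grid of width $2^{-n_2}$, rounding turns a shear or a translation into a permutation of the cells. For $f\in\cH_{n_1}$, the exact and rounded images differ only near the images of the coarse cell boundaries. The squared error is at most $2^{n_1-n_2+\poly(N)}\|f\|^2$. The support grows by a moderate factor. Thus \eqref{eq:growth} suffices. General half-spaces are obtained by a change of variables.

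For the Fourier transform $\hat f(\xi)=\int\e^{-2\pi\ii x\xi}f(x)\dd x$, it is enough to treat one variable. Let $f\in\cH_{n_1}$ be a unit vector. Then $\hat f$ is a periodic function times a sinc function, and its squared norm outside $[-\Xi,\Xi]$ is $\mathcal O(2^{n_1}/\Xi)$. Also $\|\hat f'\|=\mathcal O(2^{n_1})$. Hence $\hat f$ is $\delta$-close to $\cH_{n_2}$ for $n_2=n_1+\mathcal O(\log(1/\delta))$.

Pass to a centered grid of $4^l$ points with spacing $2^{-l}$, and apply the quantum Fourier transform. The output values are the samples of $\hat f$, up to a factor $1+\mathcal O(2^{-l}|\xi|)$. The function $\hat f$ is $2^{\mathcal O(n_1)}$-Lipschitz. For a suitable $l=\mathcal O(n_2)$, the output is therefore $\mathcal O(\delta)$-close to $\hat f$ on $|\xi|\le2^{n_2}$. Both have norm one, so they are $\mathcal O(\sqrt\delta)$-close on the whole line. Now remove the extra qubits.

\emph{Part (b).} Adjoints, conjugates, sums and products follow from the usual arithmetic of block-encodings. For a direct sum, pad all summands to a common normalization and common register sizes. Compute the description of the required circuit reversibly from the control bits, run it with a universal circuit, and uncompute the description.

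\emph{Parts (c) and (d).} We use three facts from \cite{GSLW}. Let a unitary block-encode $X/\alpha$ with $\alpha\ge2$.
\begin{itemize}
\item If $\|X\|\le1$ and $0<s<1/2$, then $(1-s)X$ is block-encoded to error $\delta$ with $\mathcal O((\alpha/s)\log(\alpha/\delta))$ calls.
\item If the nonzero singular values of $X$ are at least $1/\kappa$, with $\kappa\ge1$, then $X^+/(2\kappa)$ is block-encoded to error $\delta$ with $\mathcal O(\alpha\kappa\log(\alpha\kappa/\delta))$ calls.
\item A perturbation of size $\theta$ in the encoded block changes the output of such a transformation of degree $p$ by $\mathcal O(p\sqrt\theta)$.
\end{itemize}
These statements rest on polynomial identities and the functional calculus, and hold on any Hilbert space. The resulting unitaries are products of polynomially many implementable ones. For a product of $L$ contractions, apply the first fact with $s=1/(4L)$, using fresh ancillas for each factor. This proves (c). The other two facts give (d). \qed

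\section{Discussion}

The dependence on $\alpha_AT$ in \cite{JLMPY,LS} is optimal when the generator is a black box. Theorem~\ref{thm:main} shows that it can be improved exponentially for a standard class of PDEs with boundaries, interfaces and absorption. Theorem~\ref{thm:bqp} shows that no randomized classical algorithm achieves a polynomial bound in the same parameters, unless it can simulate all polynomial-time quantum computations.

The results are statements about asymptotic complexity. The degree of the polynomial in Theorem~\ref{thm:main} is large and grows with $d$, and we have not tried to reduce it. The hard instances use exponentially high frequencies and mirrors specified to exponentially fine precision. They say nothing about the difficulty of typical geometries. The Helmholtz bound is polylogarithmic in $k$ only when the stability constant $C_k$ is.

Two properties of the model are essential to the proof. The medium is exactly conical near every point, and a Fourier transform along a face changes only the zeroth-order coefficient $V$. Curved boundaries lack the first property. Anisotropic media, elasticity and Maxwell's equations in three dimensions in general lack the second. We leave these cases open.

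\end{document}
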